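\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\A{{\mathbb A}}
\def\OO{{\mathcal O}}
\def\FF{{\mathcal F}}
\def\JJ{{\mathcal J}}
\def\UU{{\mathcal U}}
\def\BB{{\mathcal B}}
\def\ord{\operatorname{ord}}
\def\vol{\operatorname{vol}}
\def\Res{\operatorname{Res}}
\def\Sel{\operatorname{Sel}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Odd degree hyperelliptic curves over number fields]{Most odd degree hyperelliptic curves over a number field have only one rational point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field of degree $n$ and $g\ge 2$ an integer. Order by height the curves $y^2=f(x)$, where $f$ is a monic separable polynomial of degree $2g+1$ over the integers of $K$. For $K=\Q$, B. Poonen and M. Stoll proved that the proportion of these curves with a rational point other than $\infty$ tends to $0$ as $g$ grows. We prove this for every $K$, with the bound $(g^c2^{-g})^n$ for an absolute constant $c$. In particular, for each {\sl fixed} large genus the proportion tends to $0$ as the degree of the field grows. The same is true for every $g\ge2$ along fields in which $2$ splits completely.
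\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $n$ and $\OO$ its ring of integers. Fix an integer $g\ge 2$ and put $N=2g+1$. Let $\FF$ be the set of polynomials
$$f(x)=x^N+a_1x^{N-1}+\dots+a_N\in\OO[x]$$
with discriminant $\Delta(f)\neq0$. Each $f$ defines a smooth projective genus $g$ curve $C_f:y^2=f(x)$. We use its point $\infty$ to embed $C_f$ in its jacobian $J_f$. We order $\FF$ by the {\sl height}
$$H(f)=\max_{i,\sigma}|\sigma(a_i)|^{1/i},$$
where $\sigma$ runs through the complex embeddings of $K$, and put
$$\varepsilon(K,g)=\limsup_{X\to\infty}\frac{\#\{f\in\FF\mid H(f)\le X,\ C_f(K)\ne\{\infty\}\}}{\#\{f\in\FF\mid H(f)\le X\}}.$$

One expects that $\varepsilon(K,g)=0$. B. Poonen and M. Stoll \cite{PS} proved that
$$\varepsilon(\Q,g)\le(12g+20)2^{-g},$$
and that $\varepsilon(\Q,g)<1$ for $g\ge3$. They combined a $2$-adic form of Chabauty's method with the equidistribution of $2$-Selmer elements proved by M. Bhargava and B. Gross \cite{BG}. Their method has since been applied to other families over $\Q$ and to quadratic points; see, e.g., \cite{SW,LS}. Over an arbitrary number field, Bhargava, A. Shankar and X. Wang \cite{BSW} recently showed that the $2$-Selmer groups of monic odd degree hyperelliptic curves have average size at most $3$. We know of no earlier nontrivial bound for $\varepsilon(K,g)$ with $K\ne\Q$.

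We prove (Theorem \ref{main}) that there is an {\sl absolute} constant $c$ such that
$$\varepsilon(K,g)\le\left(g^c\,2^{-g}\right)^{[K:\Q]}\quad\text{for all $K$ and all $g\ge2$}.$$
Thus the theorem of Poonen and Stoll holds over every number field. The bound does not involve the discriminant of $K$ or the way in which $2$ decomposes. So for each fixed large $g$ the expected equality $\varepsilon=0$ holds in the limit $[K:\Q]\to\infty$. We also show that for every $g\ge2$, including $g=2$, the number $\varepsilon(K,g)$ decays exponentially in the number of places of $K$ with completion $\Q_2$. We do not prove that $\varepsilon(K,g)=0$ for any single pair $(K,g)$, and for $K=\Q$ our bound is weaker than that of \cite{PS}.

A nontorsion point $P\in C_f(K)$ can be written as $2^kQ$ with $Q\in J_f(K)\setminus 2J_f(K)$. We need to know that over a $2$-adic field $F$ of degree $d$ few classes modulo $2$ arise by dividing points of the curve in this way. For $F=\Q_2$ this is done in \cite{PS} with Newton polygons in one variable. In general the logarithm of $J_f(F)$ is only a $\Z_2$-lattice of rank $gd$, which need not be stable under the integers of $F$, and $C_f(F)$ has dimension $d$ over $\Q_2$. We replace Newton polygons by a count of linearly independent monomials. Apart from a crude lower bound for the lattice, this count needs only its volume, and this is what makes the result uniform in $F$.

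Section \ref{maps} contains the count of monomials. In Section \ref{local} we apply it to hyperelliptic curves over $2$-adic fields. In Section \ref{selmer} we bound the number of Selmer elements with prescribed local behaviour over $K$. The main theorem is deduced in Section \ref{rational}.

\section{Analytic maps modulo $2$}\label{maps}

Throughout the paper $c_1,c_2,\dots$ are positive absolute constants. In this section and the next one, constants implied by $O(\cdot)$ are also absolute, and $F$ is an extension of $\Q_2$ of finite degree $d$ with ring of integers $R$. We normalize the valuation of $\bar F$ by $\ord(2)=1$ and put $|x|=2^{-d\ord(x)}$. The valuation of a vector is the least valuation of its coordinates, and a vector of valuation $0$ is called {\sl primitive}. Haar measure on $F$ is normalized by $\vol(R)=1$.

\begin{lem}\label{poly}
Let $L,L_1,\dots,L_d\ge1$ be real numbers with $\prod_j L_j\le L^d$. Let $P=(P_1,\dots,P_r)$ be a tuple of polynomials in $\Q_2[z_1,\dots,z_d]$, all of whose monomials $z^\nu$ satisfy $\sum_j\nu_j/L_j\le1$. Then the image $S$ of $P(\Q_2^d)\cap\Z_2^r$ in $\F_2^r$ has at most $2(6L)^{2d}$ elements.
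\end{lem}

\begin{proof}
Assume that $S$ is nonempty. Put $s=\lfloor\log_2\#S\rfloor$ and choose $S'\subset S$ with $2^s$ elements. Fix a monomial order in $r$ variables. The monomials that are not leading monomials of polynomials vanishing on $S'$ form a basis of the space of $\F_2$-valued functions on $S'$. These $2^s$ monomials are squarefree, and their set is closed under taking divisors. Hence each has degree at most $s$.

Substitute $P$ into them. The resulting $2^s$ polynomials in $z$ are linearly independent over $\Q_2$, because a relation with a primitive coefficient vector would reduce to a relation on $S'$. They involve only monomials $z^\nu$ with $\sum\nu_j/L_j\le s$. For such $\nu$ the cubes $\nu+[0,1]^d$ lie in the simplex $x_j\ge 0$, $\sum x_j/L_j\le s+d$. Therefore
$$2^s\le\frac{(s+d)^d}{d!}\prod_jL_j\le\bigl(eL(1+s/d)\bigr)^d.$$
Since $1+u\le2\cdot2^{u/2}$ for $u\ge0$, we get $2^{s/(2d)}\le2eL<6L$. Finally, $\#S<2^{s+1}$.
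\end{proof}

\begin{rem}
The argument is in the spirit of the linear algebra bound for zero patterns in \cite{RBG}.
\end{rem}

By a {\sl lattice} in $F^g$ we mean a compact open subgroup, i.e., a $\Z_2$-lattice of rank $gd$. For a lattice $\Lambda$ and a set $Y\subset F^g$ we put
$$\Sigma(Y,\Lambda)=\{\lambda\bmod2\Lambda\mid\lambda\in\Lambda,\ 2^k\lambda\in Y\text{ for some }k\ge0\}\subset\Lambda/2\Lambda.$$
We call a map $\Phi:R\to F^g$ {\sl standard} if
$$\Phi(t)=\Phi(0)+\tfrac12\Psi(2t),\qquad\Psi\in zR[[z]]^g,\quad\Psi'(0)\text{ primitive}.$$
Such a map satisfies $\ord(\Phi(t)-\Phi(t'))=\ord(t-t')$. It remains standard when $t$ is replaced by $t_0+t$ with $t_0\in R$.

\begin{lem}\label{key}
Let $a,b$ be positive integers and $\Lambda$ a lattice that contains $2^aR^g$ with index at most $2^{bd}$. If $\Phi$ is standard then
$$\#\Sigma(\Phi(R),\Lambda)\le(a+b)^{c_1d}.$$
\end{lem}

\begin{proof}
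Put $k_0=2bd+a+1$. We count the classes of those $\lambda\in\Lambda$ for which $2^k\lambda=\Phi(t)$ for some $t\in R$, first for all $k\ge k_0$ together and then for each $k<k_0$.

After a translation of $t$ we may assume that $\ord\Phi(t)$ attains its maximum, possibly infinite, at $t=0$. Then
$$\ord(t)=\ord(\Phi(t)-\Phi(0))\ge\ord\Phi(t).$$
Since $\Lambda\subset2^{-bd}R^g$, the equality $\Phi(t)=2^k\lambda$ gives $\ord(t)\ge k-bd$. If $k\ge k_0$ then
$$\Phi(t)-\Phi(0)-t\Phi'(0)\in t^2R^g\subset2^{k+a+1}R^g\subset2^{k+1}\Lambda.$$
Thus $\lambda$ is congruent modulo $2\Lambda$ to an element of $\Lambda\cap W$, where $W=\Q_2\Phi(0)+F\Phi'(0)$. As $\dim_{\Q_2}W\le d+1$, all $k\ge k_0$ together contribute at most $2^{d+1}$ classes.

Now fix $k<k_0$ such that $\Phi(R)$ meets $2^k\Lambda$. After another translation, $\Phi(0)\in2^k\Lambda$. Choose $i$ such that $\Psi_i'(0)$ is a unit. Then $\Psi_i$ is invertible under composition in $R[[z]]$, so we may reparametrize $\Phi$, keeping it standard, in such a way that $\Phi_i(t)=\Phi_i(0)+t$. Every $t\in R$ with $\Phi(t)\in2^k\Lambda$ now lies in
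$$M=R\cap2^k\mathrm{pr}_i(\Lambda).$$
The group $M$ contains $2^{k+a}R$ with index at most $2^{bd}$. Hence there is a $\Z_2$-basis $e_1,\dots,e_d$ of $R$ such that
$$M=\bigoplus_j2^{m_j}\Z_2e_j,\qquad0\le m_j\le k+a,\qquad\sum_j(k+a-m_j)\le bd.$$
Substitute $t=\sum_j2^{m_j}z_je_j$ in $\Phi$. For $\nu\neq0$ the coefficient of $z^\nu$ has valuation at least $\sum_j\nu_j(m_j+1)-1$. So it lies in $2^{k+1}\Lambda$ unless
$$\sum_j\frac{\nu_j}{L_j}\le1,\qquad\text{where } L_j=\frac{k+a+1}{m_j+1}.$$
Let $P(z)$ be the part of $2^{-k}\Phi$ formed by the monomials that satisfy this inequality, written in a $\Z_2$-basis of $\Lambda$. If $\Phi(t)=2^k\lambda$ then $P(z)\in\lambda+2\Lambda$. We have $1\le L_j\le1+(k+a-m_j)$, so the inequality of arithmetic and geometric means gives $\prod L_j\le(1+b)^d$. By Lemma \ref{poly}, this $k$ contributes at most $2(6b+6)^{2d}$ classes.

The total is at most $2^{d+1}+2k_0(6b+6)^{2d}\le(a+b)^{c_1d}$.
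\end{proof}

\section{Division by powers of $2$ over $2$-adic fields}\label{local}

Let $f\in R[x]$ be monic and separable of degree $N$, with roots $\alpha_1,\dots,\alpha_N$. We write $C,J,\Delta$ for $C_f,J_f,\Delta(f)$ and put $\delta=\ord\Delta$. The {\sl Weierstrass points} of $C$ are $\infty$ and the points $(\alpha_i,0)$. The basis
$$\omega=(\omega_1,\dots,\omega_g),\qquad\omega_i=x^{i-1}dx/y,$$
defines the logarithm $\log:J(F)\to F^g$. This homomorphism is a local isomorphism, its kernel is the finite torsion subgroup, and its image is a lattice $\Lambda_f$. On an open analytic disc in $C$ it is computed by termwise integration of $\omega$ (see \cite[Sect. 3]{KRZ}). Our goal is to estimate the size of
$$\Sigma_f=\Sigma(\log C(F),\Lambda_f)$$
inside the group $\Lambda_f/2\Lambda_f$ of order $2^{gd}$. Sets of this kind were introduced in \cite{PS,Stoll}.

A {\sl chart} with {\sl scale} $\gamma\in F^\times$ is a map $\varphi:R\to C(F)$ such that $\gamma^{-1}\log\circ\,\varphi$ is standard.

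\begin{lem}\label{charts}
The set $C(F)$ is covered by $O(g(1+\delta)2^{5d})$ charts, whose scales satisfy $\ord\gamma=O(g(1+\delta))$.
\end{lem}

\begin{proof}
We construct embeddings $\varphi$ of the open disc $|4t|<1$ such that
$$\varphi^*\omega=\gamma E(4t)\,dt,\qquad E\in R[[z]]^g,\quad E(0)\text{ primitive}.$$
Their restrictions to $R$ are charts, because $2^m/(m+1)\in\Z_2$ for all $m\ge0$. Since $(1+4u)^{\pm1/2}\in\Z[[u]]$, every $p\in1+16tR[16t]$ satisfies $p^{\pm1/2}\in1+4tR[[4t]]$. This applies to each of the three polynomials $p$ below.

{\sl Near $\infty$.} Put $s=16t$, $x=s^{-2}$, $p=s^{2N}f(s^{-2})$ and $y=s^{-N}p^{1/2}$. Then
\begin{equation}\label{infty}
\varphi^*\omega_i=-32\,s^{2(g-i)}p^{-1/2}\,dt.
\end{equation}
This chart covers $\infty$ and all points with $\ord x\le-8$. Indeed, at such a point $f(x)/x^N$ is a square, and hence so is $x$.

{\sl Near a root $\alpha\in F$.} Put $\beta=f'(\alpha)$, so that $0\le\ord\beta\le\delta$. Put
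$$s=16t,\quad x=\alpha+\beta s^2,\quad p=\prod_{\alpha_j\ne\alpha}\Bigl(1+\frac{\beta s^2}{\alpha-\alpha_j}\Bigr),\quad y=\beta sp^{1/2}.$$
The quotients $\beta/(\alpha-\alpha_j)$ are integral, and $\varphi^*\omega_i=32x^{i-1}p^{-1/2}dt$. This chart covers all points with $\ord(x-\alpha)\ge\delta+8$, since at such a point $(x-\alpha)/\beta$ is a square.

{\sl The remaining points.} Put $\mu(x)=\max_i\ord(x-\alpha_i)$. If $x\in F$ and $\mu(x)\ge\delta+8$, then the root nearest to $x$ is unique and therefore lies in $F$. If $\mu(x)\le-8$ then $\ord x\le-8$. So it remains to cover the points $(x_0,y_0)$ with $-8<\mu(x_0)<\delta+8$. Put
$$m=\lceil\mu(x_0)\rceil,\quad x=x_0+2^{m+4}t,\quad p=f(x)/f(x_0),\quad y=\pm y_0p^{1/2}.$$
We get two charts, which cover all points over $x_0+2^{m+4}R$. As a scale we may take $2^{m+4}/y_0$ if $x_0\in R$, and $2^{m+4}x_0^{g-1}/y_0$ otherwise. Its valuation is $O(g(1+\delta))$. There are $O(1+\delta)$ choices for $m$ and $N$ choices for a nearest root. Once they are made, $x_0$ is confined to one coset of $2^{m-1}R$, which is a union of $2^{5d}$ cosets of $2^{m+4}R$.
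\end{proof}

\begin{lem}\label{size}
\begin{itemize}
\item[(i)] $\Lambda_f\supset2^aR^g$ for a positive integer $a=O(g^3)$.
\item[(ii)] $\vol(\Lambda_f)\le2^{4g+3}|\Delta|^{-(g+4)/4}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $\Phi=\log\circ\,\varphi$ for the chart at $\infty$. This series has coefficients in $R^g$. By (\ref{infty}), the determinant of $\Phi'(0),\dots,\Phi'(g-1)$ is a unit times
$$32^g\prod_{0\le j<l<g}256(l^2-j^2).$$
Let $h=O(g^3)$ be its valuation. Then $\sum_jR\,\Phi'(j)\supset2^hR^g$. For $u\in R$ the element $\Phi(j+u)-\Phi(j)$ of $\Lambda_f$ is congruent to $u\Phi'(j)$ modulo $u^2R^g$. Hence for every $m>h$
$$2^{m+h}R^g\subset\Lambda_f+2^{2m}R^g\subset\Lambda_f+2^{m+1+h}R^g.$$
Since $\Lambda_f$ is closed, it contains $2^{2h+1}R^g$.

(ii) The volume of $\Lambda_f$ is at most the volume of $J(F)$ for the form $\omega_1\wedge\dots\wedge\omega_g$. The sums $\sum_{j=1}^g(x_j,y_j)$ with distinct $x_j$ and nonzero $y_j$ form a dense open subvariety $J^\circ\subset J$. The polynomial $u(x)=\prod(x-x_j)$ defines an \'etale map of degree $2^g$ from $J^\circ$ to the space of monic polynomials of degree $g$. Our form equals $\pm du/\prod y_j$, and $(\prod y_j)^2=\pm\prod_iu(\alpha_i)$. Therefore
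$$\vol(\Lambda_f)\le2^g\int_{F^g}\prod_{i=1}^N|u(\alpha_i)|^{-1/2}du.$$
For $w=w_0x^g+\dots+w_g$ put $\ell_0(w)=w_0$ and $\ell_i(w)=w(\alpha_i)$. The substitution $w=w_0u$ and the inequality $\vol(R^\times)\ge1/2$ give
$$\vol(\Lambda_f)\le2^{g+1}\int_{w\text{ primitive}}\ \prod_{i=0}^N|\ell_i(w)|^{-1/2}dw.$$

Put $\eta=|\Delta|^{1/2}$. The forms $\ell_i$ have integral coefficients. The determinant of any $g+1$ of them is, up to sign, a Vandermonde determinant of roots, so it has absolute value at least $\eta$. By Cramer's rule, for primitive $w$ at most $g$ of the numbers $|\ell_i(w)|$ are less than $\eta$. Thus the integrand is at most
$$\eta^{-(g+2)/2}\sum_{\#I=g}\ \prod_{i\in I}|\ell_i(w)|^{-1/2}.$$
Fix $I$ and numbers $0<\epsilon_i\le1$. The set of $w\in R^{g+1}$ with $|\ell_i(w)|\le\epsilon_i$ for all $i\in I$ is a free $R$-module of rank $g+1$. Evaluate these $g$ forms and one more on its basis, and take the determinant. This shows that its volume is at most $\eta^{-1}\prod\epsilon_i$. Now write
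$$|\ell_i|^{-1/2}=1+\tfrac12\int_0^1\mathbf 1_{|\ell_i|\le\epsilon}\,\epsilon^{-3/2}d\epsilon.$$
It follows that the integral of $\prod_{i\in I}|\ell_i|^{-1/2}$ over $R^{g+1}$ is at most $2^g\eta^{-1}$. There are at most $2^{2g+2}$ sets $I$, and (ii) follows.
\end{proof}

\begin{thm}\label{few}
We have $\#\Sigma_f\le\bigl(g(1+\delta)\bigr)^{c_2d}$.
\end{thm}

\begin{proof}
Let $\varphi$ be a chart from Lemma \ref{charts}, with scale $\gamma$. By Lemma \ref{size}, the lattice $\gamma^{-1}\Lambda_f$ satisfies the hypothesis of Lemma \ref{key} with $a,b=O(g^4(1+\delta))$. Apply that lemma to $\gamma^{-1}\log\circ\,\varphi$ and sum over the charts.
\end{proof}

We now let $f$ vary. Let $\BB$ be the $\Q$-variety of monic separable polynomials of degree $N$ and $\JJ\to\BB$ the family of jacobians. Let $\UU\subset R^N$ be the set of separable $f$ for which every torsion point of $J_f$ in $C_f(F)$ is a Weierstrass point. We use the following result \cite[Th. 7.1]{PS}: {\sl over the generic point of $\BB$, the only geometric points of the curve that are torsion in its jacobian are the Weierstrass points.}

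\begin{lem}\label{vary}
The set $\UU$ is open and has full measure in $R^N$. If $f_0\in\UU$ then $\Lambda_f=\Lambda_{f_0}$ and $\Sigma_f\subset\Sigma_{f_0}$ for all $f$ close to $f_0$.
\end{lem}

\begin{proof}
Let $f_0\in R^N$ be any separable polynomial. Over a small ball $U$ around $f_0$, the relative logarithm identifies a neighbourhood $\mathcal N$ of the zero section with $U\times2^mR^g$ for some $m$. Choose analytic sections $q_1,\dots,q_h$ through representatives of the cosets of $\mathcal N_{f_0}$ in $J_{f_0}(F)$. By properness, after shrinking $U$, the sets $q_j+\mathcal N$ partition $\JJ(F)$ over $U$. Hence $\log$ is analytic in the family, and $h$ kills the torsion of $J_f(F)$ for $f\in U$. Moreover,
$$\Lambda_f=\bigcup_j\bigl(\log q_j(f)+2^mR^g\bigr)$$
equals a fixed lattice $\Lambda$ for $f$ close to $f_0$. By the result just quoted, the $f$ for which $C_f$ contains an $h$-torsion point other than a Weierstrass point lie in a proper closed subvariety of $\BB$. So $\UU$ has full measure.

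Let $f_0\in\UU$. Every Weierstrass point of $C_{f_0}(F)$ extends to an analytic section of Weierstrass points, along which $\log$ vanishes. If $t$ is a local parameter along this section then on the curves
\begin{equation}\label{simple}
\log=t\,E(f,t),\qquad E\text{ analytic},\quad E(f_0,0)\ne0.
\end{equation}
Together with compactness of $C_{f_0}(F)$, this shows that $\UU$ is open.

Suppose that a nonzero class of $\Lambda/2\Lambda$ lies in $\Sigma_{f_j}$ for a sequence $f_j\to f_0$. We must show that it lies in $\Sigma_{f_0}$. Write $2^{k_j}\lambda_j=\log P_j$, with $\lambda_j$ in this class and $P_j\in C_{f_j}(F)$. We may assume that $\lambda_j\to\lambda$, that $P_j\to P\in C_{f_0}(F)$, and that $k_j$ is constant or tends to infinity. In the first case we are done. In the second case $\log P=0$, so $P$ is a Weierstrass point, and (\ref{simple}) gives $\lambda=\beta E(f_0,0)$ with $\beta\in F$. Let $P'_k\in C_{f_0}(F)$ be the point with $t=2^k\beta$. Then $2^{-k}\log P'_k$ tends to $\lambda$, so it lies in $\lambda+2\Lambda$ for large $k$.
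\end{proof}

In particular, $\#\Sigma_f$ is a measurable function of $f$, and we may define
$$\theta(F,g)=2^{-gd}\int_{R^N}\#\Sigma_f\,df\ \le1.$$

\begin{cor}\label{average}
We have $\theta(F,g)\le(g^{c_3}2^{-g})^d$.
\end{cor}

\begin{proof}
As a polynomial in $a_N$, the discriminant has degree $2g$ and leading coefficient $\pm N^N\in R^\times$. So the set where $|\Delta|\le\epsilon$ has measure at most $2g\,\epsilon^{1/(2g)}$. It follows that
$$\int_{R^N}|\Delta|^{-1/(4g)}df\le1+2g\int_1^\infty u^{-2}du=1+2g.$$
We have $(g(1+\delta))^{c_2}\le g^{c_4}2^{\delta/(4g)}$ for all $\delta\ge0$. Hence Theorem \ref{few} gives $\#\Sigma_f\le g^{c_4d}|\Delta|^{-1/(4g)}$, and it remains to integrate.
\end{proof}

\begin{ex}\label{example}
Let us check that $\theta(\Q_2,g)<1$ for every $g\ge2$. Following \cite{PS}, consider the curve $y^2+y=x^N+x+1$. It is isomorphic to $C_{f_0}$ with $f_0=x^N+4^{2g}x+5\cdot4^{2g}$, and it has good reduction. The only $\F_2$-point of the reduction is $\infty$. In the coordinates $u=1/x$, $w=y/x^{g+1}$ the equation becomes
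$$w^2+u^{g+1}w=u+u^{2g+1}+u^{2g+2}.$$
So the $\Q_2$-points are parametrized by $w\in2\Z_2$, and $u\in w^2\Z_2[[w]]$. The size of $\Sigma_{f_0}$ does not depend on the basis of differentials. We use the integral basis $u^{j-1}du/(2w+u^{g+1})$, $1\le j\le g$. For this basis
$$\log=(w,0,\dots,0)+\sum_{m\ge3}b_m\frac{w^m}m\in(w,0,\dots,0)+2w\Z_2^g,\qquad\text{where }b_m\in\Z_2^g.$$

The reduction is an Artin--Schreier cover with one branch point, so its jacobian has no points of order $2$. Thus $\Lambda_{f_0}$ is the logarithm of the kernel of reduction, and it lies in $2\Z_2^g$. The Newton polygon shows that $f_0$ is irreducible over $\Q_2$, so this kernel is torsion free. Comparing volumes, we get $\Lambda_{f_0}=2\Z_2^g$. Therefore $f_0\in\UU$ and $\#\Sigma_{f_0}=2$. By Lemma \ref{vary}, $\#\Sigma_f\le2<2^g$ on a neighbourhood of $f_0$.
\end{ex}

\section{Selmer groups}\label{selmer}

The average size of the Selmer group is not enough for our purpose: we need to prescribe the localizations of Selmer elements. The required upper bound is proved below by the method of \cite{BG}, where the case $K=\Q$ is treated. See \cite{BSW} for a general treatment of that method over global fields.

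We start by recalling some facts from \cite{Schaefer,BG}. Let $k$ be a field of characteristic $0$, let $f\in\BB(k)$, and let $\xi$ be the image of $x$ in $L=k[x]/(f)$. The group $H^1(k,J_f[2])$ is the group of classes of square norm in $L^\times/L^{\times2}$. A {\sl Mumford pair} of degree $m\le g$ is a pair $(u,w)$ of polynomials such that $u$ is monic of degree $m$, $\deg w<m$, and $u$ divides $f-w^2$. It defines a point of $J_f(k)$. If $u$ is prime to $f$, the Kummer map
$$\kappa:J_f(k)/2J_f(k)\hookrightarrow L^\times/L^{\times2}$$
sends this point to $(-1)^mu(\xi)$. For $k=K$, the Selmer group $\Sel_2(J_f)$ consists of the classes that lie in the image of $\kappa$ over every completion $K_v$. With normalized absolute values,
\begin{equation}\label{mass}
\#\bigl(J_f(K_v)/2J_f(K_v)\bigr)=|2|_v^{-g}\,\#J_f[2](K_v).
\end{equation}

Let $A$ be the $N\times N$ matrix with ones on the antidiagonal and zeros elsewhere. The split group $G=\mathrm{SO}(A)$ acts by $\gamma\cdot B=\gamma B\gamma^t$ on the space $V$ of symmetric matrices, which has dimension $D=N(N+1)/2$. The polynomial $f_B=(-1)^g\det(xA-B)$ is invariant. Let $\tau:L\to k$ be the coefficient of $\xi^{N-1}$. For $\alpha\in L^\times$ of square norm put $\langle p,q\rangle_\alpha=\tau(pq/\alpha)$. If this form has Gram matrix $A$ in some basis, let $B_\alpha$ be the Gram matrix of $\langle p,\xi q\rangle_\alpha$ in the same basis. Then $f_{B_\alpha}=f$, and the following statements hold \cite{BG}.
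\begin{itemize}
\item[(a)] The $G(k)$-orbit of $B_\alpha$ depends only on the class of $\alpha$, and determines it.
\item[(b)] The matrices with $f_B=f$ form one geometric orbit, with stabilizer $J_f[2]$.
\item[(c)] The matrix $B_\alpha$ exists whenever $\alpha$ is in the image of $\kappa$.
\item[(d)] If $A$ and $B_\alpha$ have a common isotropic subspace of dimension $g$ over $k$, then $\alpha$ is a square.
\end{itemize}

Let $V(K)^{\rm irr}$ be the set of $B\in V(K)$ such that $\Delta(f_B)\ne0$ and $A,B$ have no common isotropic subspace of dimension $g$ over $K$. By (a), (c), (d) and the Hasse--Minkowski theorem, the nontrivial elements of $\Sel_2(J_f)$ give distinct $G(K)$-orbits in $V(K)^{\rm irr}$.

\begin{lem}\label{integral}
Let $v$ be a finite place that does not divide $2$, and let $f\in\OO_v[x]$ be monic and separable of degree $N$. If $\alpha\in\kappa(J_f(K_v))$ then the $G(K_v)$-orbit of $B_\alpha$ meets $V(\OO_v)$.
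\end{lem}

\begin{proof}
We follow the argument of \cite{BG} for $\Z_p$. Cosets of $2J_f(K_v)$ are open, so the class of $\alpha$ is represented by a Mumford pair $(u,w)$ with $u$ prime to $f$. Choose such a pair of least degree $m$, and take $\alpha=(-1)^mu(\xi)$. It suffices to find a $\xi$-stable $\OO_v$-lattice in $L$ that is unimodular for $\langle\,,\rangle_\alpha$. Indeed, since $v\nmid 2$, such a lattice has a basis with Gram matrix $A$. If $m=0$ we take $\OO_v[\xi]$. Let $m>0$. After a small perturbation of the pair, which does not change its class, we may assume that $w$ is prime to $f$.

Let $p=\prod(x-x_j)\in K_v[x]$ be a divisor of $f-w^2$ with no integral roots. Then
$$\prod(x_j-\xi)=\prod x_j\cdot\prod(1-\xi/x_j)$$
is a square in $L$. Indeed, the second factor is a square by Hensel's lemma. The first is a square because $(\prod w(x_j))^2=\prod f(x_j)$ is the product of $(\prod x_j)^N$ and a principal unit. So factors with nonintegral roots may be discarded. By minimality of $m$, we have $u\in\OO_v[x]$.

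Write $f-w^2=uh$ with $h$ monic. Then $(-1)^{\deg h}h(\xi)$ also represents the class of $\alpha$. Suppose that $w\notin\OO_v[x]$. A primitive multiple of $f-w^2$ then has reduction of degree at most $2m-2$. So $h$ has at most $m-2$ integral roots. Discarding its other roots contradicts the minimality of $m$. Hence $w$ and $h$ lie in $\OO_v[x]$.

Let $I=(u(\xi),w(\xi))\subset\OO_v[\xi]$. We have $I^2\subset u(\xi)\OO_v[\xi]$, so the form is integral on $I$. The length of $\OO_v[\xi]/I=\OO_v[x]/(u,w)$ is the valuation of $\Res(u,w)$. The norm of $u(\xi)$ is $\pm\Res(u,w)^2$. Therefore $I$ is unimodular.
\end{proof}

Choose Haar measures on the fields $K_v$ so that $\vol(\OO_v)=1$ for finite $v$ and $\vol(\A/K)=1$, where $\A$ is the adele ring. Choose an invariant volume form $d\gamma$ on $G$ over $\Q$. These data define measures on the groups $G(K_v)$. Their product converges absolutely and is the Tamagawa measure, for which $\vol(G(\A)/G(K))=2$ (see \cite{Weil}).

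Let $T$ be a local section of $B\mapsto f_B$ over $\BB$. Under the \'etale map $(\gamma,f)\mapsto\gamma\cdot T(f)$ we have
\begin{equation}\label{jac}
dB=j_0\,d\gamma\wedge df
\end{equation}
with a constant $j_0\in\Q^\times$ that does not depend on $T$. Indeed, by (b) the ratio of the two volume forms descends to a unit on $\BB$. Since $\Delta$ is irreducible, this unit is a constant times a power of $\Delta$. It is homogeneous of weight $D-(1+\dots+N)=0$, and so it is constant.

We let a real number $X>0$ act on $V(\A)$ by multiplication at all infinite places.

\begin{lem}\label{cusp}
Let $\psi=\psi_\infty\psi_{\rm fin}$ be a nonnegative compactly supported function on $V(\A)$, with $\psi_\infty$ continuous and $\psi_{\rm fin}$ locally constant. Put
$$\Theta_X(\gamma)=X^{-nD}\sum_{B\in V(K)^{\rm irr}}\psi\bigl(X^{-1}(\gamma\cdot B)\bigr).$$
Then
$$\limsup_{X\to\infty}\int_{G(\A)/G(K)}\Theta_X\le2\int_{V(\A)}\psi.$$
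\end{lem}

\begin{proof}
In this proof implied constants may depend on $K$, $g$ and $\psi$. For fixed $\gamma$ the sum over all of $V(K)$ is a Riemann sum, so $\limsup\Theta_X(\gamma)\le\int\psi$. On compact sets the functions $\Theta_X$, $X\ge1$, are uniformly bounded. By Fatou's lemma it suffices to show that the upper limit of the integral outside a compact set can be made arbitrarily small.

Consider real vectors $(\lambda_1,\dots,\lambda_N)$ with
$$\lambda_1\ge\dots\ge\lambda_g\ge0,\qquad\lambda_{N+1-i}=-\lambda_i.$$
Let $t_\lambda\in G(\A)$ be $\mathrm{diag}(e^{\lambda_i})$ at all infinite places and $1$ at the finite ones. The sum of the positive roots of $G$ is
$$r(\lambda)=\sum_{i<j,\ i+j\le N}(\lambda_i+\lambda_j).$$
Reduction theory \cite{Borel,Godement} and the formula for Haar measure on a Siegel set give a compact set $\Omega\subset G(\A)$ such that
\begin{equation}\label{siegel}
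\int_{G(\A)/G(K)}\Theta\ll\int e^{-nr(\lambda)}\sup_{\gamma\in\Omega}\Theta(\gamma t_\lambda)\,d\lambda
\end{equation}
for every nonnegative Borel function $\Theta$ on $G(\A)/G(K)$.

If $B=(b_{ij})$ contributes to $\Theta_X(\gamma t_\lambda)$ with $\gamma\in\Omega$, then $b_{ij}$ lies in a fixed fractional ideal, and all its conjugates are $\ll Xe^{-\lambda_i-\lambda_j}$. Put $Y=\log X+Y_0$ with a large constant $Y_0$. Then $b_{ij}=0$ if $\lambda_i+\lambda_j>Y$. Otherwise there are $\ll e^{n(Y-\lambda_i-\lambda_j)}$ choices for $b_{ij}$. Since $\sum_{i\le j}(\lambda_i+\lambda_j)=0$, we obtain
$$\Theta_X(\gamma t_\lambda)\ll e^{nE(\lambda)},\qquad E(\lambda)=\sum_{i\le j}\max(0,\lambda_i+\lambda_j-Y).$$

Suppose that $\lambda_k+\lambda_{N-k}>Y$ for some $k\le g$. Then the upper left $k\times(N-k)$ block of $xA-B$ vanishes. So $f_B$ is divisible by the square of a polynomial of degree $k$, and $\Delta(f_B)=0$. If $2\lambda_g>Y$ then the upper left $g\times g$ blocks of both $A$ and $B$ vanish. Thus $\Theta_X(\gamma t_\lambda)=0$ unless
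\begin{equation}\label{region}
\lambda_j-\lambda_{j+1}\le Y\quad(1\le j<N),\qquad\lambda_g\le Y/2.
\end{equation}
Using $2\lambda_i=\sum_{j=i}^{N-i}(\lambda_j-\lambda_{j+1})$ for $i\le g$, we find
$$r(\lambda)-E(\lambda)=\sum_{i=1}^g\sum_{j=i}^{N-i}\Bigl(\min(Y,\lambda_i+\lambda_j)-(\lambda_j-\lambda_{j+1})\Bigr).$$
Under (\ref{region}) every term is nonnegative, because $\lambda_{j+1}\ge-\lambda_i$. The term with $i=1$, $j=g$ is at least $\min(Y/2,\lambda_1)$. Hence the range $\lambda_1>Y/2$ contributes $\ll Y^ge^{-nY/2}=o(1)$ to (\ref{siegel}). In the range $\lambda_1\le Y/2$ we have $E=0$.

Now apply (\ref{siegel}) to the restriction of $\Theta_X$ to the complement of the image of the compact set $\{\gamma t_\lambda\mid\gamma\in\Omega,\ \lambda_1\le M\}$. The result is $\ll\int_{\lambda_1>M}e^{-nr(\lambda)}d\lambda+o(1)$, and this integral tends to $0$ as $M\to\infty$.
\end{proof}

Let $S$ be a finite set of places that contains the infinite places, the places above $2$, and those at which $j_0$ is not a unit. Put
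$$Z_S=\prod_{v\notin S}\vol(G(\OO_v))^{-1}.$$
This number tends to $1$ as $S$ grows. For each $v\in S$ choose a set $U_v\subset\BB(K_v)$ of positive measure: a ball in $\OO_v^N$ if $v$ is finite, and a compact box if $v$ is infinite. Suppose that on a neighbourhood of $U_v$ the number $s_v=\#J_f[2](K_v)$ is constant, and that we are given there analytic sections $T_{v,1},\dots,T_{v,e_v}$ of the map $B\mapsto f_B$.

Put $f^X(x)=X^{-N}f(Xx)$. Let $\FF_U(X)$ be the set of $f\in\FF$ such that $f\in U_v$ for all finite $v\in S$ and $f^X\in U_v$ for all infinite $v$. For such $f$, call $\alpha\in\Sel_2(J_f)$ {\sl admissible} if for each $v\in S$ the $G(K_v)$-orbit of $B_\alpha$ contains one of the matrices $T_{v,j}(f)$ (for finite $v$) or $XT_{v,j}(f^X)$ (for infinite $v$).

\begin{thm}\label{count}
Let $M(X)$ be the number of pairs $(f,\alpha)$, where $f\in\FF_U(X)$ is irreducible over $K$ and $\alpha\in\Sel_2(J_f)$ is nontrivial and admissible. Then
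$$\limsup_{X\to\infty}\frac{M(X)}{\#\FF_U(X)}\le2Z_S\prod_{v\in S}\frac{e_v}{s_v}.$$
\end{thm}

\begin{proof}
For finite $v\in S$ let $\chi_v$ be the indicator function of $U_v$. For infinite $v$ let $\chi_v$ be a continuous majorant of this indicator, with compact support in the given neighbourhood. Choose a continuous compactly supported function $h_v\ge0$ on $G(K_v)$ with integral $1$, locally constant if $v$ is finite. Put
$$\psi_v(B)=\frac{\chi_v(f_B)}{s_v}\sum_{j=1}^{e_v}\ \sum_{\gamma\cdot T_{v,j}(f_B)=B}h_v(\gamma).$$
By (\ref{jac}),
$$\int\psi_v=|j_0|_v\,\frac{e_v}{s_v}\int\chi_v.$$
By (b), $\int\psi_v(\gamma\cdot T_{v,j}(f))\,d\gamma\ge1$ for $f\in U_v$. For $v\notin S$ let $\psi_v$ be the indicator function of $V(\OO_v)$ divided by $\vol(G(\OO_v))$. Put $\psi=\prod_v\psi_v$.

Let $(f,\alpha)$ be counted by $M(X)$. By admissibility and Lemma \ref{integral},
$$\int_{G(\A)}\psi\bigl(X^{-1}(\gamma\cdot B_\alpha)\bigr)d\gamma\ge1.$$
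The stabilizer of $B_\alpha$ in $G(K)$ is trivial, since $f$ is irreducible. Unfolding, we get $M(X)\le X^{nD}\int\Theta_X$. By Lemma \ref{cusp} and the product formula for $j_0$,
$$\limsup X^{-nD}M(X)\le2Z_S\prod_{v\in S}\Bigl(\frac{e_v}{s_v}\int\chi_v\Bigr).$$
On the other hand, $\#\FF_U(X)\sim X^{nD}\prod_{v\in S}\vol(U_v)$. It remains to let $\int\chi_v$ tend to $\vol(U_v)$.
\end{proof}

\section{Rational points}\label{rational}

\begin{thm}\label{main}
For every number field $K$ and every $g\ge2$,
\begin{equation}\label{product}
\varepsilon(K,g)\le2\prod_{v\mid2}\theta(K_v,g).
\end{equation}
Consequently, the following hold.
\begin{itemize}
\item[(i)] There is an absolute constant $c$ such that $\varepsilon(K,g)\le(g^c2^{-g})^{[K:\Q]}$.
\item[(ii)] For each $g\ge2$ there is a number $\theta_g<1$ such that $\varepsilon(K,g)\le2\theta_g^{\,r}$ whenever $K$ has $r$ places with completion $\Q_2$.
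\end{itemize}
\end{thm}

\begin{proof}
Fix $S$ as in Section \ref{selmer}. We first choose the sections $T_{v,j}$ near a given $f_0\in\BB(K_v)$, where $v\in S$.

Choose analytic sections $q_j$ of $\JJ$ through representatives of $J_{f_0}(K_v)/2J_{f_0}(K_v)$. We may take them to be given by Mumford pairs $(u_j,w_j)$ of degree $g$ with $u_j$ prime to $f$. The sets $q_j+2\JJ(K_v)$ are open and cover the fibre over $f_0$. By properness they cover all nearby fibres. The form attached to $(-1)^gu_j(\xi)$ depends analytically on $f$, and therefore has an analytically varying basis with Gram matrix $A$. This gives an analytic section $T_{v,j}$ whose value at $f$ lies in the orbit attached to $\kappa(q_j(f))$. The number $s_v$ is constant near $f_0$, and by (\ref{mass}) there are $|2|_v^{-g}s_v$ sections.

For $v\nmid2$ we keep all these sections. Note that if $v$ is infinite then $X$ is a square in $K_v$. Hence $C_f\cong C_{f^X}$ over $K_v$, and multiplication by $X$ matches the orbits attached to points of the two jacobians. So at places not above $2$ admissibility imposes no condition on a Selmer element.

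For $v\mid2$ we take $f_0$ in the set $\UU$ of Lemma \ref{vary}. On a small ball $U_v\subset\UU$ around $f_0$, the lattice $\Lambda=\Lambda_f$ and the classes $\log q_j(f)\bmod2\Lambda$ are constant. Put
$$\Sigma_{U_v}=\bigcup_{f\in U_v}\Sigma_f,\qquad\rho(U_v)=\frac{\#\Sigma_{U_v}}{\#(\Lambda/2\Lambda)}.$$
We keep only those sections whose class lies in $\Sigma_{U_v}$. The homomorphism from $J_{f_0}(K_v)/2J_{f_0}(K_v)$ to $\Lambda/2\Lambda$ is surjective, so $e_v/s_v=|2|_v^{-g}\rho(U_v)$. By the product formula,
$$\prod_{v\in S}\frac{e_v}{s_v}=\prod_{v\mid2}\rho(U_v).$$

Let the sets $U_v$ be small enough for these choices, and let $f\in\FF_U(X)$ be irreducible. Suppose that $P\in C_f(K)$ and $P\ne\infty$. Then $P$ is not a Weierstrass point. Since $f$ lies in $\UU$ at the places above $2$, the point $P$ has infinite order. By the Mordell--Weil theorem, $P=2^kQ$ with $k\ge0$ and $Q\in J_f(K)\setminus2J_f(K)$. At each $v\mid2$ the class of $\log Q$ lies in $\Sigma_f$. Thus $\kappa(Q)$ is a nontrivial admissible element of $\Sel_2(J_f)$. Reducible polynomials have density zero, as one sees by reduction modulo many primes. By Theorem \ref{count}, the polynomials with $C_f(K)\ne\{\infty\}$ have upper density in $\FF_U(X)$ at most
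\begin{equation}\label{box}
2Z_S\prod_{v\mid2}\rho(U_v).
\end{equation}

It remains to average (\ref{box}). The condition $H(f)\le X$ says that, at each infinite place, all coefficients of $f^X$ have absolute value at most $1$. Up to a set of arbitrarily small measure, this region is a finite union of sufficiently small boxes in $\BB(K_v)$ with disjoint interiors. For each finite $v\in S$ choose a compact open set of separable polynomials in $\OO_v^N$ whose measure is arbitrarily close to $1$. If $v\mid2$, take it inside $\UU$. Partition it into balls of equal small radius. The polynomials in $\FF$ that we have left out have arbitrarily small density.

Let $v\mid 2$. By Lemma \ref{vary}, for each fixed $f$ the ball $U_v$ that contains $f$ satisfies $\Sigma_{U_v}=\Sigma_f$ once the radius is small enough. By dominated convergence, as the radius tends to $0$ the sum $\sum_{U_v}\rho(U_v)\vol(U_v)$ tends to a limit that is at most $\theta(K_v,g)$. Therefore
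$$\varepsilon(K,g)\le2Z_S\prod_{v\mid2}\theta(K_v,g).$$
Letting $S$ grow, we obtain (\ref{product}).

Since $\sum_{v\mid2}[K_v:\Q_2]=[K:\Q]$, assertion (i) follows from Corollary \ref{average}, with $c=c_3+1$. Every factor $\theta(K_v,g)$ is at most $1$, so (ii) follows from Example \ref{example}, with $\theta_g=\theta(\Q_2,g)$.
\end{proof}

\begin{cor}
There is an absolute constant $g_0$ with the following property. For every $g\ge g_0$ and every number field $K$, the polynomials $f\in\FF$ with $C_f(K)=\{\infty\}$ have lower density at least $1-2^{-g[K:\Q]/2}$.
\end{cor}

\begin{proof}
Choose $g_0$ so that $g^c\le2^{g/2}$ for all $g\ge g_0$, and apply Theorem \ref{main}(i).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} M. Bhargava, B.H. Gross, {\sl The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point}. In: Automorphic representations and $L$-functions, Tata Inst. Fund. Res., Mumbai, 2013, 23--91; arXiv:1208.1007.

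\bibitem{BSW} M. Bhargava, A. Shankar, X. Wang, {\sl Geometry-of-numbers methods over global fields II: Coregular representations}. arXiv:2604.16978.

\bibitem{Borel} A. Borel, {\sl Some finiteness properties of adele groups over number fields}. Publ. Math. IH\'ES {\bf 16} (1963), 5--30.

\bibitem{Godement} R. Godement, {\sl Domaines fondamentaux des groupes arithm\'etiques}. S\'eminaire Bourbaki, exp. 257 (1962/63).

\bibitem{KRZ} E. Katz, J. Rabinoff, D. Zureick-Brown, {\sl Uniform bounds for the number of rational points on curves of small Mordell--Weil rank}. Duke Math. J. {\bf 165} (2016), 3189--3240.

\bibitem{LS} J. Laga, A.A. Swaminathan, {\sl A positive proportion of monic odd-degree hyperelliptic curves of genus $g\ge4$ have no unexpected quadratic points}. arXiv:2405.09421.

\bibitem{PS} B. Poonen, M. Stoll, {\sl Most odd degree hyperelliptic curves have only one rational point}. Ann. of Math. (2) {\bf 180} (2014), 1137--1166.

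\bibitem{RBG} L. R\'onyai, L. Babai, M.K. Ganapathy, {\sl On the number of zero-patterns of a sequence of polynomials}. J. Amer. Math. Soc. {\bf 14} (2001), 717--735.

\bibitem{Schaefer} E.F. Schaefer, {\sl 2-descent on the Jacobians of hyperelliptic curves}. J. Number Theory {\bf 51} (1995), 219--232.

\bibitem{SW} A. Shankar, X. Wang, {\sl Rational points on hyperelliptic curves having a marked non-Weierstrass point}. Compos. Math. {\bf 154} (2018), 188--222.

\bibitem{Stoll} M. Stoll, {\sl Chabauty without the Mordell--Weil group}. arXiv:1506.04286.

\bibitem{Weil} A. Weil, Adeles and algebraic groups. Progress in Math. {\bf 23}, Birkh\"auser, Boston, 1982.

\end{thebibliography}

\end{document}
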